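\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\apmd}{ap\,md}

\begin{document}

\title[Lipschitz solutions of the Plateau-Douglas problem]{Lipschitz solutions of the Plateau-Douglas problem in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite configuration of rectifiable closed curves, possibly intersecting, in a proper metric space with a local quadratic isoperimetric inequality. Creutz and Fitzi proved that, under the Douglas condition, $\Gamma$ bounds a H\"older continuous area minimizer of prescribed genus. We show that there is an area minimizer which is Lipschitz up to the boundary. We need neither curvature assumptions nor the Douglas condition, and we also treat prescribed boundary parametrizations, non-orientable surfaces and many non-proper spaces. The main step shows that every disc of class $W^{1,q}$, $q>2$, with Lipschitz boundary values has a Lipschitz reparametrization of the same area. It also follows that a complete metric space admits a quadratic isoperimetric inequality if and only if it is Lipschitz $1$-connected. This answers a question of Lytchak, Wenger and Young.
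\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Introduction}
By the work of Douglas and Rad\'o, every rectifiable Jordan curve in $\R^n$ bounds a disc of least area \cite{Dou31,Rad30}. Morrey carried this over to homogeneously regular Riemannian manifolds \cite{Mor48}. The version with several boundary curves and higher genus, known as the Plateau-Douglas problem, was solved in these settings by Douglas and Jost \cite{Dou39,Jos85}. Metric spaces were treated by Lytchak-Wenger, Guo-Wenger and Fitzi-Wenger \cite{LW17,GW20,FW21}, and self-intersecting curves by Hass and Creutz \cite{Has91,Cre22}.

Creutz and Fitzi \cite[Theorem 1.2]{CF20} proved that in a proper metric space $X$ every configuration $\Gamma$ of rectifiable closed curves which satisfies the Douglas condition bounds an area minimizer. If $X$ admits a local quadratic isoperimetric inequality, their minimizer is H\"older continuous. If moreover $X$ is geodesic and locally of curvature bounded above, and $\Gamma$ has finite total curvature, it is locally Lipschitz in the interior.

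Minimizers that are Lipschitz up to the boundary have since been obtained for discs in the presence of an upper curvature bound. See \cite[Theorem 2.2]{DLPS25} for proper $\mathrm{CAT}(0)$ spaces and the recent paper of Lytchak and Stadler \cite{LS26} for $\mathrm{CAT}(\kappa)$ spaces. These results use that the minimal disc inherits the curvature bound. Under a quadratic isoperimetric inequality alone, even the existence of \emph{some} filling with controlled Lipschitz constant is stated as an open question by Lytchak, Wenger and Young \cite{LWY20}. In proper geodesic spaces they construct $\alpha$-H\"older fillings for every $\alpha<1$. We show that the isoperimetric inequality alone yields Lipschitz area minimizers of every topological type.

\subsection{Main result}
Throughout, $M$ is a smooth compact connected surface with $k\geq1$ boundary components. Let $\Gamma$ be a configuration of $k$ rectifiable closed curves in a complete metric space $X$. As in \cite{CF20}, $\Lambda(M,\Gamma,X)$ consists of the maps in $W^{1,2}(M,X)$ whose traces on the boundary components parametrize the curves of $\Gamma$, in some order and with some orientations. We set
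\[
a(M,\Gamma,X):=\inf\{\Area(u):u\in\Lambda(M,\Gamma,X)\}.
\]
For a map $\gamma\colon\partial M\to X$, let $\Fill(\gamma)$ be the infimal area of maps in $W^{1,2}(M,X)$ with trace $\gamma$. We begin with the smooth case.

\begin{thm}\label{thm:smooth}
Let $X$ be a complete, homogeneously regular Riemannian manifold, let $M$ be orientable and assume that $a(M,\Gamma,X)<\infty$. Then there is a Lipschitz map $u\in\Lambda(M,\Gamma,X)$ with $\Area(u)=a(M,\Gamma,X)$.
\end{thm}

We outline the main idea. The isoperimetric inequality provides almost minimal discs of class $W^{1,q}$ for some $q>2$. Among the reparametrizations of such a disc we minimize the $p$-energy, and then let $p$ tend to infinity. The energy density of a minimizer cannot concentrate much. Indeed, the first variation forces a concentrated density to lie, at suitable scales, along almost parallel lines. Such lines can be lengthened by bending them into waves, and this lowers the energy. Quantitatively, we find that a $p$-energy minimizer lies in $W^{1,p'}$ for $p'=p+cp^{1/4}$, with a norm larger by a factor of at most $6^{1/p}$. When this step is iterated, the product of the factors converges.

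Only the domain is deformed in this argument, so the target may be very general. Following \cite{GW20}, we say that $X$ is \emph{$1$-complemented in some ultracompletion} if for some non-principal ultrafilter $\omega$ on $\mathbb N$ there is a $1$-Lipschitz retraction of the ultrapower $X_\omega$ onto $X$. Proper spaces, $\mathrm{CAT}(0)$ spaces, dual Banach spaces and injective spaces have this property.

\begin{thm}\label{thm:main}
Let $X$ be a complete metric space admitting a local quadratic isoperimetric inequality. Assume that $X$ is proper or, more generally, $1$-complemented in some ultracompletion.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is orientable and $a(M,\Gamma,X)<\infty$, then there is a Lipschitz map $u\in\Lambda(M,\Gamma,X)$ with $\Area(u)=a(M,\Gamma,X)$.
\item Whether or not $M$ is orientable, every Lipschitz map $\gamma\colon\partial M\to X$ with $\Fill(\gamma)<\infty$ has a Lipschitz extension $u\colon M\to X$ with $\Area(u)=\Fill(\gamma)$.
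\end{enumerate}
\end{thm}

Thus the H\"older and the interior Lipschitz regularity in parts (i) and (ii) of \cite[Theorem 1.2]{CF20} both improve to global Lipschitz regularity, under weaker hypotheses than those of either part. The isoperimetric inequality cannot be omitted, since Morrey found a complete Riemannian manifold in which some Jordan curve bounds only discontinuous minimizers \cite[p.~809]{Mor48}.

Unlike the minimizers of \cite{CF20}, ours need not be infinitesimally isotropic on $M\setminus u^{-1}(\Gamma)$, and if the Douglas condition fails they may collapse parts of $M$ to curves. The loss of isotropy is unavoidable. A conformal parametrization of a Euclidean cone of angle $2\pi\beta<2\pi$ behaves like $|z|^\beta$ at the vertex, compare \cite[Example 8.3]{LW17}.

\subsection{Lipschitz connectedness and reparametrizations}
A metric space is \emph{Lipschitz $1$-connected} if there is $K$ such that every $L$-Lipschitz loop extends to a $KL$-Lipschitz disc. The next result needs no compactness assumption, and $\ell_0=\infty$ is allowed.

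\begin{thm}\label{thm:connected}
Let $X$ be a complete metric space admitting a $(C,\ell_0)$-quadratic isoperimetric inequality, and let $\eps>0$. Every $L$-Lipschitz curve $\gamma\colon S^1\to X$ of length at most $\ell_0$ extends to a $KL$-Lipschitz disc of area at most $\Fill(\gamma)+\eps$, where $K$ depends only on $C$. In particular, a complete metric space admits a quadratic isoperimetric inequality if and only if it is Lipschitz $1$-connected.
\end{thm}

This answers the question from \cite{LWY20}. It applies to complete geodesic planes and spheres which are Ahlfors $2$-regular and linearly locally contractible, a case that is singled out there. All the results above rest on the following one.

\begin{thm}\label{thm:reparam}
Let $X$ be a complete metric space, $q>2$, and let $u\in W^{1,q}(D,X)$ have Lipschitz trace $\gamma$. Then there is a Lipschitz map $\varphi\colon\bar D\to\bar D$ which is the identity on $S^1$, covers almost every point exactly once, and satisfies
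\[
\Lip(u\circ\varphi)\leq C_q\big(\|\nabla u\|_{L^q}+\Lip(\gamma)\big),\qquad \Area(u\circ\varphi)=\Area(u).
\]
The constant $C_q$ depends only on $q$.
\end{thm}

The range of $q$ is optimal, because maps of class $W^{1,2}$ can be unbounded.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and known facts. Section~\ref{sec:stable} is the core of the paper and proves a reverse H\"older inequality for energy densities. Theorems~\ref{thm:reparam} and~\ref{thm:connected} are deduced in Section~\ref{sec:discs}. In Section~\ref{sec:general} we pass from discs to arbitrary surfaces and prove Theorems~\ref{thm:main} and~\ref{thm:smooth}. The appendix proves the form of the Alberti-Cs\"ornyei-Preiss covering theorem that we use.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
The open unit disc is $D$, and $\T=\R^2/\mathbb Z^2$. The Lebesgue measure of a set $F$ is $|F|$. For matrices, $\|B\|$ is the operator norm, $A:B=\tr(A^TB)$ and $|B|^2=B:B$. The symmetric part of $B$ is $\sym B$, and $\lambda_{\min},\lambda_{\max}$ are the eigenvalues of a symmetric matrix. We write $\ell(c)$ for the length of a curve and $\ell(Q)$ for the side length of a square. Constants implied by $\lesssim$ and $O(\cdot)$ are universal unless a subscript indicates otherwise.

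A \emph{frame} is a positively oriented orthonormal basis $(\tau,\nu)$ of $\R^2$. Given a frame, $(x,y)$ are the corresponding coordinates and $P^{\tau\tau},P^{\tau\nu},P^{\nu\nu}$ the entries of a symmetric matrix $P$. Frames need not be parallel to the sides of the squares under consideration.

\subsection{Metric space valued Sobolev maps}
Let $X$ be a complete metric space. We use the Sobolev spaces $W^{1,q}(M,X)$, traces and approximate metric derivatives $\apmd u_z$ as in \cite{LW17,CF20}. Given a Riemannian metric $g$ on $M$, let $|\nabla u|(z)$ be the maximum of the seminorm $\apmd u_z$ on unit vectors. Energy and area are
\[
E(u)=E(u,g):=\int_M|\nabla u|^2,\qquad \Area(u):=\int_M\mathbf J(\apmd u_z),
\]
where $\mathbf J(s)=\pi/|\{s\leq1\}|$. The energy is conformally invariant, and the area is invariant under biLipschitz changes of variables. We need three standard facts, see \cite[Sections 1.6 and 1.12]{KS93} and \cite[Sections 3--5]{LW17}.
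\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $q>2$, then $u\in W^{1,q}$ has a $(1-2/q)$-H\"older representative, with constant controlled by $\|\nabla u\|_{L^q}$. We always use this representative. It maps null sets to $\mathcal H^2$-null sets, and $\Area(u)=\int_X\#u^{-1}(x)\,d\mathcal H^2(x)$.
\item\label{F2} If $q\geq2$ and $u_n\to u$ in $L^q$ with $\|\nabla u_n\|_{L^q}$ bounded, then $u\in W^{1,q}$, the traces converge, and $\|\nabla\cdot\|_{L^q}$ and $\Area$ are lower semicontinuous along the sequence.
\item\label{F3} Sobolev maps whose traces agree along a common Lipschitz boundary glue to a Sobolev map.
\end{enumerate}
We also use the metric version of Morrey's $\eps$-conformality lemma.

\begin{thm}[{\cite[Theorem 1.4 and Section 5]{FW20}}]\label{thm:morrey}
For $u\in W^{1,2}(D,X)$ and $\eps>0$ there is a diffeomorphism $\varphi$ of $\bar D$ with $E(u\circ\varphi)\leq\frac4\pi\Area(u)+\eps$.
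\end{thm}

The space $X$ admits a \emph{$(C,\ell_0)$-quadratic isoperimetric inequality} if every Lipschitz loop $c$ with $\ell(c)\leq\ell_0$ is the trace of a map in $W^{1,2}(D,X)$ of area at most $C\ell(c)^2$. We speak of a \emph{local} quadratic isoperimetric inequality if this holds for some $C,\ell_0>0$, and omit the word local if $\ell_0=\infty$.

\subsection{Boundary parametrizations}
Let $[h]$ denote the $H^{1/2}$-seminorm of a function on the circle.

\begin{lem}\label{lem:collar}
Let $c\colon S^1\to X$ be $L$-Lipschitz, let $h\in H^{1/2}$ be $2\pi$-periodic and real-valued, and set $\gamma(e^{it})=c(e^{i(t+h(t))})$. There is $H\in W^{1,2}(S^1\times[0,1],X)$ with traces $c$ and $\gamma$, with zero area and with $E(H)\lesssim L^2(1+[h]^2)$. If $h$ is Lipschitz, one can instead achieve $\Lip(H)\lesssim L(1+\Lip(h))$.
\end{lem}

\begin{proof}
We may assume that the mean of $h$ lies in $[0,2\pi]$. Let $\tilde h$ be a function on the cylinder with traces $0$ and $h$ and with controlled $W^{1,2}$-norm, respectively Lipschitz constant. Put $H=c(e^{i(t+\tilde h)})$. This map factors through a Lipschitz curve, so its area vanishes.
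\end{proof}

Two rectifiable maps $\partial M\to X$ are \emph{equivalent} if on each component they are weakly monotone, orientation preserving reparametrizations of the same constant speed curve. Recall that $W^{1,3/2}(S^1)\subset H^{1/2}(S^1)$. By the lemma, a loop $\gamma$ of class $W^{1,3/2}$ is thus joined to its constant speed parametrization by a homotopy of zero area and of energy $\lesssim\|\gamma'\|_{L^{3/2}}^2$. If $\gamma$ is Lipschitz, the homotopy can be taken $O(\Lip(\gamma))$-Lipschitz. Hence we can replace a trace of class $W^{1,3/2}$ by any equivalent one of this class, keeping the area and controlling the energy or the Lipschitz constant. We call this \emph{attaching collars}. Rougher traces are covered by the following lemma, which goes back to \cite[Lemma 4.8]{LW18}.

\begin{lem}[{\cite[Lemma 3.2]{CF20}}]\label{lem:speed}
Let $X$ be complete and admit a local quadratic isoperimetric inequality, and let $M$ be orientable. For $u\in\Lambda(M,\Gamma,X)$ and $\eps>0$ there is $v\in\Lambda(M,\Gamma,X)$ with $\Area(v)\leq\Area(u)+\eps$ whose trace has constant speed on each boundary component.
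\end{lem}

\section{Stable weights}\label{sec:stable}

In this section $q>2$ is fixed and $p\geq q$. For a $2\times2$ matrix $B$ with positive determinant set
\[
J_p(B):=\|B^{-1}\|^p\det B.
\]

\begin{defn}
A nonnegative $f\in L^1(\T)$ is \emph{$p$-stable} if $\int J_p(DG)f\geq\int f$ for every biLipschitz homeomorphism $G$ of $\T$ which is homotopic to the identity.
\end{defn}

\begin{thm}\label{thm:RH}
There is $c=c(q)\in(0,1]$ such that every $p$-stable $f$ satisfies
\[
\int_\T f^{1+\theta}\leq6\Big(\int_\T f\Big)^{1+\theta},\qquad\text{where }\theta=cp^{-3/4}.
\]
\end{thm}

What matters later is that the exponent $3/4$ is smaller than $1$. For the proof we fix a $p$-stable $f$ with $\int f=1$ and write $d\mu=f\,dz$.

\subsection{First variation and width functions}

\begin{lem}\label{lem:stress}
There is a measurable field $P$ of symmetric positive semidefinite matrices of trace one such that, for every Lipschitz vector field $V$ on $\T$,
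\begin{equation}\label{eq:stress}
\int\big(P-\tfrac1pI\big):DV\,d\mu=0.
\end{equation}
\end{lem}

\begin{proof}
As $t\searrow0$ we have, uniformly on $\T$,
\[
J_p(I-tDV)=1+tp\lambda_{\max}(\sym DV)-t\tr DV+O(t^2).
\]
Testing stability with $G=\id-tV$ gives $\frac1p\int\tr S\,d\mu\leq\int\lambda_{\max}(S)\,d\mu$ for all fields $S=\sym DV$. The right-hand side is sublinear on the space of all symmetric matrix fields in $L^1(\mu)$. By the Hahn-Banach theorem, the left-hand side extends from the fields $\sym DV$ to a linear functional obeying the same bound. This functional is given by a bounded field $P$. Almost everywhere $P:S\leq\lambda_{\max}(S)$ for all symmetric matrices $S$, which means that $P\geq0$ and $\tr P=1$.
\end{proof}

Our test fields come from the following form of a covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP05}, proved in the appendix. Fischer and Kneuss \cite{FK19} used that theorem to construct maps with large Jacobian on a small set. For $0<\sigma\leq1$ put
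\[
\Delta_\sigma:=\{(s,t):0\leq t\leq1,\ |s|\leq\sigma t\}.
\]

\begin{lem}\label{lem:ACP}
Fix a frame and an open set $F\subset\R^2$ of finite measure. There are Lipschitz functions $v,w\colon\R^2\to[0,2\sqrt{|F|/\sigma}]$ such that, almost everywhere,
\[
0\leq v_x\leq1,\qquad|v_y|\leq1/\sigma,\qquad(w_x,w_y)\in\Delta_\sigma,\qquad v_x+w_y\geq\mathbf 1_F.
\]
\end{lem}

From now on $\eps>0$ is smaller than a suitable universal constant. For a square $Q$ let $Q^\circ:=\{z\in Q:\dist(z,\partial Q)\geq\eps\ell(Q)\}$. Given a frame, a \emph{$\sigma$-width function for $Q$} is a Lipschitz function $w$ which vanishes outside $Q$ and satisfies
\[
|w|\leq\eps^3\ell(Q),\qquad\dist(\nabla w,\Delta_\sigma)\leq\eps\quad\text{almost everywhere}.
\]

\begin{lem}\label{lem:width}
Fix a frame and $\sigma\in[\eps,1]$. Let $\mathcal R$ be a family of disjoint squares in a square $Q$, of total area at most $\eps^{21}|Q|$. There are a $\sigma$-width function $w$ for $Q$ and a Lipschitz function $v$ vanishing outside $Q$ such that, up to null sets,
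\begin{enumerate}[label=(\alph*)]
\item $-\eps\leq v_x\leq2$ and $|v_y|\leq2/\sigma$;
\item $\nabla v$ and $\nabla w$ oscillate by at most $\eps$ on each $R\in\mathcal R$;
\item $v_x+w_y\geq1-\eps$ on each $R\in\mathcal R$ which meets $Q^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $\ell(Q)=1$, put $N=\eps^{-3}$ and define
\[
\rho(z):=\sup_{R\in\mathcal R}\big(N\ell(R)-\dist(z,R)/N\big)_+.
\]
This function is $1/N$-Lipschitz, and $\rho\geq N\ell(R)$ on $R$. Each nonempty open ball $B(z,\rho(z))$ lies within distance $3N^2\ell(R)$ of some $R$. So the union $F$ of these balls has measure at most $49N^4\eps^{21}=49\eps^9$. Lemma~\ref{lem:ACP} provides functions $v_0,w_0$ for $F$ which are bounded by $14\eps^4$ and have gradients bounded by $2/\eps$.

Let $\phi$ be a smooth probability density supported in $D$, and put
\[
v_1(z):=\int v_0(z+\rho(z)\zeta)\phi(\zeta)\,d\zeta.
\]
The maps $z\mapsto z+\rho(z)\zeta$ are biLipschitz, so the chain rule gives, almost everywhere,
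\[
\nabla v_1(z)=\int\nabla v_0(z+\rho(z)\zeta)\phi(\zeta)\,d\zeta+O(\eps^2).
\]
Define $w_1$ from $w_0$ in the same way. The gradient conditions of Lemma~\ref{lem:ACP} are convex. Hence the first three hold for $v_1,w_1$ up to $O(\eps^2)$, and $(v_1)_x+(w_1)_y\geq1-O(\eps^2)$ on every $R$. For two points of the same $R$ the averaging kernels differ by $O(1/N)$ in $L^1$. Thus $\nabla v_1$ and $\nabla w_1$ oscillate by $O(\eps^2)$ on $R$.

Finally let $v=\chi v_1$ and $w=\chi w_1$, where $\chi=\min\{1,2\dist(\cdot,\R^2\setminus Q)/\eps\}$. The terms involving $\nabla\chi$ are $O(\eps^3)$. Since $\ell(R)\leq\eps^{10}$, the function $\chi$ oscillates by $O(\eps^9)$ on $R$, and it equals $1$ on $R$ if $R$ meets $Q^\circ$. As $\Delta_\sigma$ is convex and contains $0$, all assertions follow.
\end{proof}

\subsection{Buckling}
We show that $\mu$ cannot be concentrated near almost parallel lines at two consecutive scales. The competitor stretches the domain across the lines and then bends them, much like a Nash-Kuiper corrugation or a buckling rod.

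\begin{lem}\label{lem:buckle}
There are $K\geq1$ and $\delta>0$, depending only on $q$, with the following property. Let $\sigma=K^{-3}p^{-1/2}$ and $\eps\leq K^{-4}p^{-1}$, and fix a frame. Let $w_Q$ be a $\sigma$-width function for a square $Q\subset\T$ with $\ell(Q)\leq1/2$. Let $\mathcal G$ be a family of disjoint squares in $Q$ on which $\partial_yw_Q\geq1-K^{-4}$ almost everywhere, and let $w_R$ be a $\sigma$-width function for each $R\in\mathcal G$. Then
\[
S:=\bigcup_{R\in\mathcal G}\{z\in R^\circ:\partial_yw_R(z)\geq1-K^{-4}\}
\]
satisfies $\mu(Q\setminus S)\geq\delta\mu(Q)$.
\end{lem}

\begin{proof}
The number $K$ will be large, and implied constants do not depend on it. Put $\alpha=Kp^{-1/2}$ and $\eta=\alpha\sigma=K^{-2}p^{-1}$. Note that $(1+\alpha)\eps\leq2\eta$ and $\alpha K^{-4}=\sigma$. For $R\in\mathcal G$ set $r_R=\eps^2\ell(R)$ and $\chi_R=\min\{1,\dist(\cdot,\R^2\setminus R)/(\eps\ell(R))\}$. For $\vartheta\in[0,2\pi]$ define
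\[
G(z):=z+w_Q\,\nu+\alpha\sum_{R\in\mathcal G}\Big(r_R\chi_R\sin\big(\tfrac x{r_R}+\vartheta\big)\,\nu-2w_R\cos\big(\tfrac x{r_R}+\vartheta\big)\,\tau\Big).
\]
The summands are uniformly Lipschitz and vanish outside disjoint squares. So $G$ is Lipschitz, and it is the identity outside $Q$. Write $\nabla w_Q=(s,t)+O(\eps)$ and $\nabla w_R=(s',t')+O(\eps)$ with $(s,t),(s',t')\in\Delta_\sigma$, and put $\kappa=\cos(x/r_R+\vartheta)$. Almost everywhere in $Q$,
\[
DG=B+O(\eta),\qquad B=\begin{pmatrix}1&a\\b&d\end{pmatrix},\qquad d=1+t,
\]
where $a=0$, $b=s$ outside the squares of $\mathcal G$, and $a=-2\alpha\kappa t'$, $b=s+\alpha\kappa\chi_R$ on $R\in\mathcal G$.

We use two elementary observations. First, for $d'>1$ the Cauchy-Schwarz inequality gives $(\zeta-a'\xi)^2\leq d'^2(\zeta^2+a'^2\xi^2/(d'^2-1))$, and hence
\begin{equation}\label{eq:triangular}
\Big\|\begin{pmatrix}1&a'\\0&d'\end{pmatrix}^{-1}\Big\|^2\leq1+\frac{a'^2}{d'^2-1}.
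\end{equation}
Second, $B$ is the product of a similarity and such a triangular matrix:
\begin{equation}\label{eq:factor}
B=\begin{pmatrix}1&-b\\b&1\end{pmatrix}\begin{pmatrix}1&a'\\0&d'\end{pmatrix},\qquad a'=\frac{a+bd}{1+b^2},\quad d'=\frac{d-ab}{1+b^2}.
\end{equation}

We claim that throughout $Q$
\begin{equation}\label{eq:rough}
1\leq\det B\leq2+4\alpha^2,\qquad\|B^{-1}\|^2\leq1+100\alpha^2.
\end{equation}
Outside the squares of $\mathcal G$ either $B=I$, or \eqref{eq:triangular} applied to $B^T$ gives $\|B^{-1}\|^2\leq1+\sigma^2$. On $R\in\mathcal G$ we have $|a|,|b|\leq2\alpha$, $ab\leq2\eta$ and $2-2K^{-4}\leq d\leq2$. Thus $1.9\leq\det B\leq2+4\alpha^2$. If $\alpha\leq1/10$, then $d'\geq3/2$ and $|a'|\leq6\alpha$, and we apply \eqref{eq:triangular} and \eqref{eq:factor}. If $\alpha\geq1/10$, then $\|B^{-1}\|^2\leq|B|^2/(\det B)^2\leq(5+8\alpha^2)/3\leq1+100\alpha^2$. This proves \eqref{eq:rough}.

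It follows that $B^{-1}DG=I+O(1/(Kp))$. For large $K$ we obtain $\det DG\geq1/2$ and
\begin{equation}\label{eq:loss}
J_p(DG)\leq2J_p(B)\leq4(1+K^2)e^{50K^2}=:K'.
\end{equation}
In particular, $G$ is a quasiregular map of the plane. By the Stoilow factorization \cite[Section 5.5]{AIM09} it is a quasiconformal homeomorphism followed by an entire function. The latter is affine because $G$ is the identity outside $Q$. So $G$ is quasiconformal, and its inverse has bounded derivative. Hence $G$ defines a biLipschitz homeomorphism of $\T$ homotopic to the identity.

On $S$ we have $\chi_R=1$ and $t,t'=1+O(K^{-4})$. Therefore $b=\alpha\kappa+O(\sigma)$, $a=-2b+O(\sigma)$ and $d=2+O(K^{-4})$. This gives $a'=O(\sigma)$, $3/2\leq d'\leq3$ and $b^2=\alpha^2\kappa^2+O(\eta)$. By \eqref{eq:triangular}, \eqref{eq:factor} and Bernoulli's inequality, for large $K$,
\begin{align*}
J_p(DG)&\leq6\big(1+O(\sigma^2)\big)^{p/2}(1+b^2)^{1-p/2}\\
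&\leq10(1+K^2\kappa^2/p)^{1-p/2}\leq10(1+K^2\kappa^2)^{1/q-1/2}\qquad\text{on }S.
\end{align*}
Fix $K$ so large that the mean of the last expression over $\vartheta$ is at most $1/2$. Averaging the stability inequality over $\vartheta$ and using \eqref{eq:loss} yields $\mu(Q)\leq\frac12\mu(Q)+K'\mu(Q\setminus S)$. So $\delta=1/(2K')$ works.
\end{proof}

\subsection{Stopping squares}
Let $K$, $\delta$ and $\sigma$ be as in Lemma~\ref{lem:buckle}. With a large number $n_0=n_0(q)$, to be fixed later, set
\[
n=\lceil n_0p^{2/3}\rceil,\qquad\eps=n^{-5},\qquad h_j=\eps^{-22j}\quad(j\geq1).
\]
We may assume that $\eps\leq K^{-4}/(4p)\leq\sigma$. Translate the dyadic grid of $\T$ by $\xi\in\T$. Let $\mathcal Q_j$ be the family of maximal grid squares with $\mu(Q)>h_j|Q|$, and put
\[
\Omega_j=\bigcup_{Q\in\mathcal Q_j}Q,\qquad Z_j=\bigcup_{Q\in\mathcal Q_j}(Q\setminus Q^\circ).
\]
The \emph{children} of $Q\in\mathcal Q_j$ are the members of $\mathcal Q_{j+1}$ contained in $Q$. Since $\mu(Q)\leq4h_j|Q|$, their total area is at most $4\eps^{22}|Q|$, so Lemma~\ref{lem:width} applies to them. To control the boundary layers $Z_j$ we choose $\xi$ uniformly at random, in the spirit of \cite{NTV03}. Let $A_j$ be the expectation of $\mu(\Omega_j)$.

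\begin{lem}\label{lem:layers}
The expectation of $\mu(Z_j)$ is $\lesssim\eps^{1/4}A_j$.
\end{lem}

\begin{proof}
Let $Q(z,r)$ be the axis-parallel square with centre $z$ and side $r$. Let $r(z)$ be the largest $r\in[0,1]$ with $\mu(Q(z,r))\geq\eps^{-1/2}h_jr^2$. This number does not depend on $\xi$.

For $Q\in\mathcal Q_j$, first consider the points $z\in Q\setminus Q^\circ$ with $r(z)<\eps\ell(Q)$. Cover $Q\setminus Q^\circ$ by $O(1/\eps)$ squares of side $\eps\ell(Q)/2$. If one of them contains such a point $z$, it lies in $Q(z,\eps\ell(Q))$ and has mass at most $\eps^{3/2}h_j|Q|$. So these points have total mass $\lesssim\eps^{1/2}\mu(Q)$.

Now fix $z$ with $r=r(z)>0$, and choose a dyadic length $s$ with $\eps^{-1/4}r/2\leq s<\eps^{-1/4}r$. Note that $r\leq s<1$. With probability $1-O(\eps^{1/4})\geq1/2$ the square $Q(z,r)$ lies in one grid square of side $s$. That square then has mass greater than $h_js^2$, so $z$ lies in some $Q\in\mathcal Q_j$ with $\ell(Q)\geq r$. Suppose that in addition $z\notin Q^\circ$ and $r\geq\eps\ell(Q)$. Then $z$ is within $\eps\ell$ of the grid lines of mesh $\ell$ for one of the dyadic lengths $\ell\in[r,r/\eps]$. This has probability $O(\eps\log(1/\eps))$. Hence the probability that $z$ is a point of $Z_j$ not covered by the previous paragraph is at most $O(\eps^{1/4})$ times the probability that $z\in\Omega_j$. Integrate with respect to $\mu$.
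\end{proof}

Fix $\xi$. For $Q\in\mathcal Q_j$ let $P_Q$ be the $\mu$-average of $P$ over $Q$. Let $P_j$ be equal to $P_Q$ on each such $Q$ and to $P$ outside $\Omega_j$. Then $(P_j)$ is a $\mu$-martingale of positive semidefinite matrices of trace one. Part (a) of the next lemma is a simple quantitative relative of the rank-one theorems in \cite{Alb93,DR16}.

\begin{lem}\label{lem:tests}
Let $Q\in\mathcal Q_j$ and $Q^*=Q^\circ\cap\Omega_{j+1}$.
\begin{enumerate}[label=(\alph*)]
\item We have
\[
\lambda_{\min}(P_Q)\mu(Q)\lesssim\mu(Q\setminus Q^*)+\int_Q\Big(\frac1p+|P_{j+1}-P_j|\Big)\,d\mu.
\]
\item For every frame and every $m\geq1/2$ there is a $\sigma$-width function $w$ for $Q$ such that the union $U$ of the children on which $w_y\geq1-K^{-4}$ almost everywhere satisfies
\[
\mu(Q\setminus U)\lesssim_q\mu(Q\setminus Q^*)+\int_Q\big(\eps+|P_{j+1}^{\tau\tau}-m|+\sqrt p\,|P_{j+1}^{\tau\nu}|\big)\,d\mu.
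\]
\end{enumerate}
\end{lem}

\begin{proof}
The field $P-P_{j+1}$ has mean zero on each child and vanishes on the rest of $Q$. So if $V$ is Lipschitz, vanishes outside $Q$, and $DV$ oscillates by $O(\eps)$ on each child, then \eqref{eq:stress} gives
\begin{equation}\label{eq:test}
\int_Q\big(P_{j+1}-\tfrac1pI\big):DV\,d\mu=O(\eps)\mu(Q).
\end{equation}

For (a) choose a frame of eigenvectors of $P_Q$, with $\nu$ belonging to $\lambda_{\min}$. Apply Lemma~\ref{lem:width} to the children of $Q$, with $1$ in place of $\sigma$, and take $V=v\tau+w\nu$. Then $|DV|\lesssim1$ and
\[
P_Q:DV=\lambda_{\max}(P_Q)v_x+\lambda_{\min}(P_Q)w_y\geq\lambda_{\min}(P_Q)\mathbf 1_{Q^*}-O(\eps).
\]
Since $\eps\leq1/p$, (a) follows from \eqref{eq:test}.

For (b) apply Lemma~\ref{lem:width} with the given frame and with $\sigma$, and take $V=v\tau$. By \eqref{eq:test},
\[
\big(m-\tfrac1p\big)\int_Qv_x\,d\mu\lesssim\int_Q\big(\eps+|P_{j+1}^{\tau\tau}-m|+\sigma^{-1}|P_{j+1}^{\tau\nu}|\big)\,d\mu.
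\]
Here $m-1/p\geq1/2-1/q>0$ and $v_x\geq-\eps$. On a child which meets $Q^\circ$ and is not part of $U$ we have $w_y\leq1-K^{-4}+\eps$, and so $v_x\geq K^{-4}-2\eps\geq K^{-4}/2$. These children cover $Q^*\setminus U$, which proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:RH}}

\begin{prop}\label{prop:decay}
If $n_0$ is large enough, then $A_{j+3n}\leq A_j/2$ for all $j\geq1$.
\end{prop}

\begin{proof}
Suppose that $A_{j+3n}>A_j/2$. By Lemma~\ref{lem:layers}, the expectation of $\sum_{i=j}^{j+3n-1}\mu(Z_i)$ is $\lesssim n^{-1/4}A_j$, and thus at most $A_j/4$. So we can fix $\xi$ with
\[
\mu(\Omega_{j+3n})>\tfrac14\mu(\Omega_j)+\sum_{i=j}^{j+3n-1}\mu(Z_i).
\]
The estimates below are homogeneous in $\mu$. Keeping the squares fixed, we may therefore rescale $\mu$ so that $\mu(\Omega_j)=1$. Put
\[
e_i=\int|P_{i+1}-P_i|^2\,d\mu+\mu(\Omega_i\setminus\Omega_{i+1})+\mu(Z_i),\qquad l_i=\int_{\Omega_i}\lambda_{\min}(P_i)\,d\mu.
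\]
Martingale differences are orthogonal and $|P|\leq1$, so $\sum_{i=j}^{j+3n-1}e_i\leq3$.

Equip each $Q\in\mathcal Q_i$ with a frame of eigenvectors of $P_Q$, with $\nu$ belonging to $\lambda_{\min}$. Every positive semidefinite matrix $B$ of trace one satisfies
\[
(B^{\tau\nu})^2=(B^{\tau\tau}-\lambda_{\min}(B))(B^{\nu\nu}-\lambda_{\min}(B))\leq B^{\nu\nu}-\lambda_{\min}(B).
\]
For $i'>i$ we have $\int_QP_{i'}^{\nu\nu}\,d\mu=\lambda_{\min}(P_Q)\mu(Q)$. Consequently
\begin{equation}\label{eq:align}
\sum_{Q\in\mathcal Q_i}\int_Q(P_{i'}^{\tau\nu})^2\,d\mu\leq l_i-l_{i'}.
\end{equation}
In particular $(l_i)$ is non-increasing. Some $i\in[j,j+n)$ has $e_i\leq3/n$. Summing Lemma~\ref{lem:tests}(a) over $\mathcal Q_i$ gives
\[
l_{j+n}\leq l_i\lesssim n^{-1/2}+1/p.
\]
Next, among the $n$ indices $j+n,j+n+2,\dots,j+3n-2$ there is one, again called $i$, with
\begin{equation}\label{eq:good}
e_i+e_{i+1}\leq\frac9n,\qquad l_i-l_{i+2}\leq\frac{3l_{j+n}}n\lesssim n^{-3/2}+\frac1{pn}.
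\end{equation}

Let $Q\in\mathcal Q_i$ and $m=P_Q^{\tau\tau}\geq1/2$. Lemma~\ref{lem:tests}(b) gives a width function $w_Q$ and a set $U$. Let $\mathcal G$ consist of the children that make up $U$. Apply the same lemma to each $R\in\mathcal G$, still with the frame of $Q$ and the same $m$, to obtain $w_R$. Let $S_Q$ be the resulting set from Lemma~\ref{lem:buckle}. We add the estimates for all $Q$ and $R$, as well as the masses $\mu(R\setminus R^\circ)$. The Cauchy-Schwarz inequality, \eqref{eq:align} and \eqref{eq:good} give
\begin{align*}
\sum_{Q\in\mathcal Q_i}\mu(Q\setminus S_Q)&\lesssim_q\eps+\sqrt{e_i+e_{i+1}}+\sqrt{p\,(l_i-l_{i+2})}\\
&\lesssim n^{-1/2}+p^{1/2}n^{-3/4}\lesssim n_0^{-1/2}.
\end{align*}
By Lemma~\ref{lem:buckle} the left-hand side is at least $\delta\mu(\Omega_i)\geq\delta/4$. This is a contradiction if $n_0$ is large in terms of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RH}]
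For every $\xi$ the set $\{f>h_j\}$ lies in $\Omega_j$ up to a null set. With $H=n^{440n}$ we have $h_{1+3ni}\leq H^i$ for $i\geq1$. So Proposition~\ref{prop:decay} gives $\mu(\{f>H^i\})\leq2^{-i}$. Since $n\log n\lesssim_qp^{3/4}$, we can choose $c=c(q)$ such that $H^\theta\leq3/2$. Then
\[
\int f^{1+\theta}=\int f^\theta\,d\mu\leq\sum_{i\geq0}(3/2)^{i+1}2^{-i}=6.\qedhere
\]
\end{proof}

\section{Lipschitz discs}\label{sec:discs}

\subsection{Proof of Theorem~\ref{thm:reparam}}
After a biLipschitz change of variables, $u$ is defined on the square $\Sigma=[-1/4,1/4]^2$. We may assume that $u$ is non-constant and rescale $X$ so that $\|\nabla u\|_{L^q}+\Lip(\gamma)=1$. Reflections in the sides of $\Sigma$ extend $u$ to a periodic map on $\R^2$, that is, to a map on $\T$. Its graph $Y\subset\T\times X$ is compact.

For $p\geq q$ let $\mathcal F_p$ be the set of continuous maps $\psi\colon\T\to\T$ homotopic to the identity such that
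\[
U_\psi:=(\psi,u\circ\psi)\in W^{1,p}(\T,Y)\qquad\text{and}\qquad\det D\psi\geq0\text{ almost everywhere}.
\]
Put $N_p=\inf_{\psi\in\mathcal F_p}\|\nabla U_\psi\|_{L^p}$. The identity shows that $N_q\lesssim1$. If $N_p$ is finite, then it is attained. Indeed, a minimizing sequence subconverges uniformly by \ref{F1}, the norm is lower semicontinuous by \ref{F2}, and the sign condition is preserved because Jacobians are weakly continuous in $W^{1,p}$ for $p>2$.

Let $\psi$ be a minimizer, and let $G$ be a biLipschitz homeomorphism of $\T$ homotopic to the identity. Then $\psi\circ G^{-1}\in\mathcal F_p$, and a change of variables gives
\[
\int|\nabla U_\psi|^p\leq\int|\nabla(U_\psi\circ G^{-1})|^p\leq\int J_p(DG)|\nabla U_\psi|^p.
\]
So $|\nabla U_\psi|^p$ is $p$-stable. By Theorem~\ref{thm:RH} we have $\psi\in\mathcal F_{p'}$ and $N_{p'}\leq6^{1/p'}N_p$ for $p'=p+cp^{1/4}$. Define $p_0=q$ and $p_{i+1}=p_i+cp_i^{1/4}$. Then $p_{i+1}^{3/4}\geq p_i^{3/4}+c/2$, so $\sum1/p_i<\infty$. Hence all $N_{p_i}$ are bounded by some $L=L(q)$.

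As $\T$ has area one, a subsequence of the minimizers converges uniformly to a map $\psi$ which lies in every $\mathcal F_p$ and satisfies $\|\nabla U_\psi\|_{L^p}\leq L$ for all $p$. Thus $\psi$ and $u\circ\psi$ are $L$-Lipschitz.

It remains to restore the boundary values. Lift $\psi$ to $\tilde\psi\colon\R^2\to\R^2$. Since $\tilde\psi-\id$ is periodic and Lipschitz, the lift can be chosen with $|\tilde\psi-\id|\leq b$ for some $b=b(q)$. Let $r=2+4b$, and let $\chi\colon\R^2\to[0,1]$ be a $2$-Lipschitz function equal to $1$ on $r\Sigma$ and to $0$ outside $2r\Sigma$. Put $\Psi=\id+\chi\cdot(\tilde\psi-\id)$. Then $\Psi^{-1}(\Sigma)\subset r\Sigma$. With the radial retraction $\pi\colon\R^2\to\Sigma$, define
\[
\varphi(z):=\pi(\Psi(2rz)),\qquad z\in\Sigma.
\]
This map is the identity on $\partial\Sigma$, and $\Lip(\varphi)\lesssim_q1$. The square $\Sigma$ is the union of two closed sets, on one of which $\varphi(z)=\tilde\psi(2rz)$ and on the other of which $\varphi$ takes values in $\partial\Sigma$. On the first set $u\circ\varphi$ is $2rL$-Lipschitz, and on the second it equals $\gamma\circ\varphi$. Since $\Sigma$ is convex, $\Lip(u\circ\varphi)\lesssim_q1$.

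The same decomposition shows that $\det D\varphi\geq0$ almost everywhere. As $\varphi$ has degree one, almost every point of $\Sigma$ has exactly one preimage. By \ref{F1}, the multiplicities of $u$ and $u\circ\varphi$ agree $\mathcal H^2$-almost everywhere, and so do their areas.\qed

\subsection{Proof of Theorem~\ref{thm:connected}}
In proper spaces, area minimizing discs of class $W^{1,q}$ with prescribed trace were constructed in \cite{LW16,Cre22}. To dispense with properness we combine Ekeland's principle with Gehring's lemma, a device due to Marcellini and Sbordone \cite{MS83}. The following preparation uses a version of the collar trick from \cite{Cre22}.

\begin{lem}\label{lem:energy}
Let $X$ be complete and let $u\in W^{1,2}(D,X)$ have trace $\gamma\in W^{1,3/2}(S^1,X)$. There is $u'\in W^{1,2}(D,X)$ with trace $\gamma$ such that
\[
\Area(u')\leq\Area(u),\qquad E(u')\lesssim\Area(u)+\|\gamma'\|_{L^{3/2}}^2.
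\]
\end{lem}

\begin{proof}
We may assume that $\ell:=\ell(\gamma)>0$ and, attaching collars, that $\gamma$ has constant speed. Define $\hat u\colon D\to X\times\R^2$ by
\[
\hat u(z)=\begin{cases}(u(2z),0)&|z|\leq1/2,\\ \big(\gamma(z/|z|),\ \ell\,(2|z|-1)z/|z|\big)&|z|>1/2.\end{cases}
\]
Then $\Area(\hat u)\leq\Area(u)+O(\ell^2)$. Theorem~\ref{thm:morrey} gives a diffeomorphism $\varphi$ with $E(\hat u\circ\varphi)\lesssim\Area(u)+\ell^2$. By conformal invariance we may assume that $\varphi$ preserves orientation and fixes the cube roots of unity. The second component of $\hat u\circ\varphi$ has trace $\ell\varphi|_{S^1}$, so $\ell^2[\varphi|_{S^1}]^2\lesssim\Area(u)+\ell^2$.

Write $\varphi(e^{it})=e^{i(t+h(t))}$. The oscillation of $h$ is at most $2\pi$. An arc of length at most $2\pi/3$ is mapped to an arc of length at most $4\pi/3$, whose length is therefore comparable to its chord. Hence $[h]\lesssim1+[\varphi|_{S^1}]$. The first component of $\hat u\circ\varphi$ has trace $\gamma\circ\varphi$ and the same area as $u$. Attaching the homotopy of Lemma~\ref{lem:collar} to it gives $u'$.
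\end{proof}

\begin{prop}\label{prop:disc}
Let $X$ be complete and admit a $(C,\ell_0)$-quadratic isoperimetric inequality. Let $\gamma\colon S^1\to X$ be $L$-Lipschitz with $\Fill(\gamma)\leq A<\infty$. For every $\eps>0$, $\gamma$ extends to a $K\sqrt{A+L^2}$-Lipschitz disc of area at most $\Fill(\gamma)+\eps$. Here $K$ depends only on $C$ and on an upper bound for $(A+L^2)/\ell_0^2$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is non-constant. Rescale $X$ so that $A+L^2=1$, and replace $D$ by the unit square $\Sigma$. Constants $C_1,C_2,C_3$ will depend only on $C$ and on an upper bound for the rescaled $\ell_0^{-1}$. For $0<t\leq1$ consider $F=\Area+tE$ on the set $\mathcal A$ of maps in $W^{1,2}(\Sigma,X)$ with trace $\gamma$. By Lemma~\ref{lem:energy} there is a universal $C_0$ such that
\[
\mathcal A_0:=\{u\in\mathcal A:F(u)\leq\Fill(\gamma)+C_0t\}
\]
is nonempty. On $\mathcal A_0$ we have $E\leq C_0$.

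Give $\mathcal A_0$ the metric $|\{u\neq v\}|$. A Cauchy sequence $(u_n)$ converges in this metric to a measurable map. For fixed $x_0\in X$ the functions $d(x_0,u_n)$ are bounded in $W^{1,2}$, hence in $L^4$, so the convergence also holds in $L^2$. By \ref{F2}, $\mathcal A_0$ is complete and $F$ is lower semicontinuous on it. Ekeland's variational principle \cite{Eke74} provides $u\in\mathcal A_0$ with
\begin{equation}\label{eq:ekeland}
F(u)\leq F(v)+t\,|\{u\neq v\}|
\end{equation}
for all $v\in\mathcal A_0$. The inequality is trivial for all other $v\in\mathcal A$.

Put $\varrho=1+|\nabla u|$ in the interior of $\Sigma$ and $\varrho=1$ on $\partial\Sigma$. For $z\in\Sigma$ and $0<r\leq1$, let $B_r$ be the intersection of $\Sigma$ with the square of side $2r$ centred at $z$. This is a rectangle with sides in $[r,2r]$. For almost every $r$ the trace $c$ of $u$ on $\partial B_r$ is a loop of class $W^{1,2}$ with speed $\lesssim\varrho$. Set
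\[
b(r):=r^{2/3}\Big(\int_{\partial B_r}\varrho^{3/2}\Big)^{4/3}.
\]
Then $r^2+\ell(c)^2\lesssim b(r)$.

If $\ell(c)\leq\ell_0$, then $c$ has a filling of area at most $\min\{\Area(u|_{B_r}),C\ell(c)^2\}$. By Lemma~\ref{lem:energy} and scaling, we may assume that this filling has energy $\lesssim(1+C)b(r)$. We glue it to $u|_{\Sigma\setminus B_r}$ and apply \eqref{eq:ekeland}. The area has not increased, so $E(u|_{B_r})\lesssim(1+C)b(r)$. If $\ell(c)>\ell_0$, then $E(u|_{B_r})\leq C_0\lesssim b(r)/\ell_0^2$. In both cases $\int_{B_r}\varrho^2\leq C_1b(r)$. Applying this with a suitable radius in $(r,2r)$ gives, for all $r\leq1/2$,
\[
\frac1{r^2}\int_{B_r}\varrho^2\leq C_2\Big(\frac1{r^2}\int_{B_{2r}}\varrho^{3/2}\Big)^{4/3}.
\]
Extend $\varrho$ to the plane by reflections. Gehring's lemma \cite[Theorem 6.6]{Giu03} shows that $\|\varrho\|_{L^q(\Sigma)}\leq C_3$ for some $q>2$ depending only on $C_2$. Neither $q$ nor $C_3$ depends on $t$. Since $\Area(u)\leq\Fill(\gamma)+C_0t$, the proposition follows from Theorem~\ref{thm:reparam} on choosing $t$ small.
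\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
Apply Proposition~\ref{prop:disc} to the constant speed parametrization of $\gamma$, with $\ell(\gamma)$ as the Lipschitz bound and with $A=C\ell(\gamma)^2$. The ratio in that proposition is at most $C+1$. Attaching a collar gives the required extension of $\gamma$. Conversely, a Lipschitz $1$-connected space admits a quadratic isoperimetric inequality, because an $L$-Lipschitz disc has area at most $\pi L^2$ and collars reduce the claim to constant speed curves.
\end{proof}

\section{General case}\label{sec:general}

In this section $X$ is complete and admits a local quadratic isoperimetric inequality. An \emph{arc} in $M$ is a smoothly embedded interval which meets $\partial M$ transversally and exactly in its endpoints. It is \emph{essential} unless it separates $M$ into two pieces one of which is a disc. Surfaces obtained by cutting along arcs are identified with smooth surfaces by biLipschitz maps.

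\subsection{Lipschitz approximation}

\begin{lem}\label{lem:dense}
If $\gamma\colon\partial M\to X$ is Lipschitz, then $\Fill(\gamma)$ is the infimum of the areas of the Lipschitz extensions of $\gamma$.
\end{lem}

\begin{proof}
Let $u\in W^{1,2}(M,X)$ have trace $\gamma$, and let $\eps>0$. Choose finitely many disjoint arcs which cut $M$ into a disc. Each of them lies in a strip of parallel arcs. On almost every arc of such a strip, $u$ is a curve of class $W^{1,2}$ which agrees with the traces from both sides, and with $\gamma$ at its endpoints. Cutting along such arcs turns $u$ into a Sobolev disc with trace of class $W^{1,2}$. Reparametrize this trace to have constant speed on each copy of each arc. The result is an equivalent Lipschitz loop. By Proposition~\ref{prop:disc} it bounds a Lipschitz disc of area at most $\Area(u)+\eps$. This disc takes the same values on the two copies of each arc, so it descends to a Lipschitz extension of $\gamma$.
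\end{proof}

\subsection{Reductions of minimizing sequences}
We obtain uniform Lipschitz bounds by cutting along curves with controlled image length. As in \cite{Jos85,FW21}, such curves are found with the collar lemma.

\begin{lem}\label{lem:cut}
Suppose that $M$ is not a disc, and let $A,\eta>0$. There is $b=b(M,A,\eta)$ such that for every Lipschitz map $u\colon M\to X$ with $\Area(u)\leq A$ one of the following holds. Either $\ell(u\circ c)\leq b$ for some essential arc $c$, or $\ell(u\circ c)\leq\eta$ for some smooth simple closed curve $c$ in the interior which is parallel to a boundary component.
\end{lem}

\begin{proof}
We first find a smooth metric $g$ with $E(u,g)\leq2A+1$. Fix a smooth metric $g_0$. For small $t>0$, the inscribed John ellipses of the norms $\apmd u+t|\cdot|_{g_0}$ define a measurable Riemannian metric comparable to $g_0$. It dominates $\apmd u$, and its area is at most $\frac4\pi\int\mathbf J(\apmd u+t|\cdot|_{g_0})\leq2A$. By dominated convergence, a sufficiently close mollification serves as $g$. By conformal invariance we may assume that $g$ is flat or hyperbolic with geodesic boundary.

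Let $H=2\pi(2A+1)/\eta^2$. We claim that, for some $h=h(M,H)>0$, the surface contains one of the following:
\begin{itemize}
\item a conformal copy of $S^1\times(0,H)$ whose circles are parallel to a boundary component;
\item a conformal copy of $[0,1]\times(0,h)$ whose horizontal segments are essential arcs.
\end{itemize}
By Fubini's theorem and the Cauchy-Schwarz inequality, some circle then satisfies $\ell(u\circ c)^2\leq2\pi E(u,g)/H\leq\eta^2$, or some segment satisfies $\ell(u\circ c)^2\leq E(u,g)/h$.

If $g$ is flat, then up to scaling $M$ is $S^1\times[0,T]$, possibly with antipodal points of one boundary circle identified. We use the circles if $T\geq H$, and the geodesic arcs orthogonal to them otherwise.

Let $g$ be hyperbolic, and fix a boundary component, of length $\ell$ say. If $\ell$ is small in terms of $H$, the collar lemma \cite[Theorem 4.1.1]{Bus92}, applied in the double of $M$, provides the cylinder. Otherwise note that an embedded normal collar of width $w$ has area $\ell\sinh w\leq2\pi|\chi(M)|$. So at a width bounded in terms of $M$ and $H$ the collar first touches itself or another boundary component. This yields a simple geodesic arc of bounded length, orthogonal to $\partial M$ at both ends. It is essential by the Gauss-Bonnet theorem. Its double is a simple closed geodesic of bounded length, and the half of its collar lying in $M$ contains the required rectangle. The closed geodesics used here are two-sided, so for non-orientable $M$ the collar lemma can be applied in the orientation cover.
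\end{proof}

\begin{prop}\label{prop:uniform}
Let $u_n\colon M\to X$ be Lipschitz maps of bounded area, and let $\gamma_n\colon\partial M\to X$ be uniformly Lipschitz maps equivalent to $u_n|_{\partial M}$. Assume that any two points of $\gamma_n(\partial M)$ are joined in $X$ by a curve of length bounded independently of $n$. Then, after passing to a subsequence, the $\gamma_n$ have uniformly Lipschitz extensions $v_n\colon M\to X$ with $\Area(v_n)\leq\Area(u_n)+o(1)$.
\end{prop}

\begin{proof}
We use downward induction on $\chi(M)\leq1$. For the disc the claim follows from Proposition~\ref{prop:disc}. Otherwise, by Lemma~\ref{lem:cut} and after passing to a subsequence, there are either essential arcs $c_n$ with $\ell(u_n\circ c_n)$ bounded, or boundary-parallel curves $c_n$ with $\ell(u_n\circ c_n)\to0$. By the classification of surfaces there are only finitely many such arcs and curves up to diffeomorphisms which preserve each boundary component and its orientation. Precomposing $u_n$ with such a diffeomorphism does not affect the hypotheses. So we may assume that $c_n=c$ for all $n$.

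Suppose that $c$ is an essential arc, and cut $M$ along it. Each of the one or two resulting components has Euler characteristic greater than $\chi(M)$. Reparametrize $u_n$ to have constant speed on $c$ and on each component of $\partial M\setminus c$. This gives uniformly Lipschitz boundary data on the cut surface, to which the induction hypothesis applies. The extensions agree on the two copies of $c$ and hence descend to $M$. Attaching collars restores the boundary values $\gamma_n$.

Suppose that $c$ is parallel to a boundary component. By Theorem~\ref{thm:connected}, $u_n\circ c$ bounds Lipschitz discs of area $o(1)$. Cut $M$ along $c$ and cap off both new boundary circles with these discs. We obtain Lipschitz maps on a disc $M'$ and on a surface $M''$ with $\chi(M'')=\chi(M)+1$, of total area at most $\Area(u_n)+o(1)$. If $M''$ is closed, replace the map on $M''$ by a constant with value in $\gamma_n(\partial M)$. Apply the induction hypothesis to each piece with nonempty boundary, with boundary values $\gamma_n$.

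We may assume that the resulting uniformly Lipschitz maps are constant on the two caps. Indeed, we can precompose with fixed Lipschitz self-maps of $M'$ and $M''$ which are the identity near the boundary, collapse the cap to a point and are injective elsewhere. This does not change the area. By hypothesis and the uniform Lipschitz bound, the two constant values are joined by a curve of bounded length. Replace the caps by a tube and map the tube onto this curve. This adds no area and defines $v_n$ on $M$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with (ii). By Lemma~\ref{lem:dense} there are Lipschitz extensions of $\gamma$ whose areas tend to $\Fill(\gamma)$. The first of them joins any two points of $\gamma(\partial M)$ by curves of bounded length. So Proposition~\ref{prop:uniform} yields uniformly Lipschitz extensions $v_n$ with $\Area(v_n)\to\Fill(\gamma)$.

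We pass to the limit as in \cite{GW20,LS26}. The pointwise ultralimit $v_\omega\colon M\to X_\omega$ is a Lipschitz extension of $\gamma$. The functions $d_n(z,z')=d(v_n(z),v_n(z'))$ are uniformly Lipschitz and bounded on $M\times M$. Hence a subsequence converges uniformly to the corresponding function $d_\omega$ of $v_\omega$. The map $z\mapsto d_n(z,\cdot)$ into the Banach space $C(M)$ induces the same distances as $v_n$ and thus has the same area, and likewise for $v_\omega$. By \ref{F2}, $\Area(v_\omega)\leq\Fill(\gamma)$. Composing $v_\omega$ with a $1$-Lipschitz retraction $X_\omega\to X$ gives the desired minimizer.

For (i), Lemma~\ref{lem:speed} shows that $a(M,\Gamma,X)$ is the infimum of $\Fill(\gamma)$ over the constant speed parametrizations $\gamma\colon\partial M\to X$ of $\Gamma$. Equivalent parametrizations have the same filling area, and there are only finitely many equivalence classes. So the infimum is attained by some $\gamma$, and we apply (ii) to it.
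\end{proof}

\subsection{Translation to the smooth setting}
A complete Riemannian manifold is proper by the Hopf-Rinow theorem. If it is homogeneously regular, it admits a local quadratic isoperimetric inequality. The metric notions of Sobolev map and area agree with the Riemannian ones. See \cite[Sections 2.3 and 5.5]{CF20} for these facts. Theorem~\ref{thm:smooth} is therefore a special case of Theorem~\ref{thm:main}(i).

\section{Appendix}

For completeness we derive Lemma~\ref{lem:ACP} by the argument of \cite{ACP05}.

\begin{proof}[Proof of Lemma~\ref{lem:ACP}]
It suffices to treat $\sigma=1$. Indeed, if $v',w'$ work for $\sigma=1$ and the set $\{(x,y/\sigma):(x,y)\in F\}$, then we take $v=v'(x,y/\sigma)$ and $w=\sigma w'(x,y/\sigma)$. The gradient conditions are closed and convex, so they survive locally uniform limits. Exhausting $F$, we may thus assume that $F$ is a union of $N$ squares of a grid of mesh $h$.

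Order the centres of these squares by declaring $(x,y)\leq(x',y')$ if $|y'-y|\leq x'-x$. Remove chains with at least $\sqrt N$ elements for as long as possible. At most $\sqrt N$ chains are removed. The remaining set splits into at most $\sqrt N$ antichains, as one sees by repeatedly removing its minimal elements. Every chain lies on the graph $y=g_i(x)$ of a $1$-Lipschitz function, and every antichain on a $1$-Lipschitz graph over the $y$-axis.

The squares belonging to the $i$-th chain lie in the stripe $\{|y-g_i(x)|\leq h\}$. Put
\[
W(x,y)=\sum_i\min\{(y-g_i(x)+h)_+,2h\},\qquad w(x,y)=\sup_{s\geq0}\big(W(x,y+s)-s\big).
\]
Both functions are Lipschitz, take values in $[0,2h\sqrt N]=[0,2\sqrt{|F|}]$, and are non-decreasing in the directions $(\pm1,1)$. Hence $|w_x|\leq w_y$. Moreover,
\[
w(x,y)-y=\sup_{y'\geq y}\big(W(x,y')-y'\big)
\]
is non-increasing in $y$. It is locally constant in $y$ inside the stripes, because $W_y\geq1$ there. So $w_y\leq1$, with equality almost everywhere on the stripes. The function $v$ is constructed in the same way from the antichains, with $x$ and $y$ interchanged.
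\end{proof}

\end{document}
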